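# Smoluchowski processes and recovery of the shape of the observation region from count data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Independent Brownian particles, started from a Poisson process in $\mathbb R^d$, are counted in an unknown compact region. We ask whether the law of the counts determines the region up to a rigid motion, and prove that it does for every region if and only if $d\le 3$. No convexity, connectedness or boundary regularity is needed, and it suffices to record at equally spaced times whether the region is empty. In $\mathbb R^4$ a cylinder and a double cone produce the same count process, and we find all such pairs in that dimension. In every dimension, a region whose convex hull is a polytope is determined. We also solve the scenery reconstruction problem for Brownian motion without drift on the sphere $S^n$: all open and closed sets can be reconstructed up to isometry if and only if $n\le 2$.

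## 1 Introduction

Consider a cloud of identical particles that diffuse independently, and an observer who sees only how many of them lie in a fixed region. Smoluchowski used the fluctuations of this number to measure the motion of the particles; see Kac (1959, Chapter III). In that experiment the region is known and the motion is not. Here the motion is known and the region is not. In the spirit of Kac (1966), we ask whether the counts reveal its shape.

**The model.** Let $(\xi_j)$ be a Poisson process in $\mathbb R^d$ of rate $\lambda>0$. Let $Y^{(j)}$ be independent copies of a standard Brownian motion $Y$, independent of $(\xi_j)$. The *Smoluchowski process* of a compact set $B$ is
$$N_B(t)=\sum_j \mathbf 1\{\xi_j+Y^{(j)}_t\in B\},\qquad t\ge0 .$$
Null sets do not affect its law. We therefore work with *windows*: non-empty compact sets $B$ such that every neighbourhood of every point of $B$ meets $B$ in positive volume. Each compact set of positive volume differs from exactly one window by a null set.

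Two windows are *indistinguishable* if their Smoluchowski processes have the same finite dimensional distributions. A window is *determined* if every window indistinguishable from it is congruent to it. Reflections count as congruences.

**Related literature.** Goldenshluger and Jacobovic (2021) express the generating functional of $N_B$ through expected volumes of intersections of randomly shifted copies of $B$. They invert the two-fold intersection volume of a known ball to estimate characteristics of the motion. Their formula is our starting point.

For an unknown window, two-fold intersections are not enough. Under isotropic motion they depend only on the distribution of distances in $B$, and Mallows and Clark (1970) found non-congruent convex polygons for which this distribution is the same. Uniqueness results from second-order data concern special classes. The full directional covariogram determines planar convex bodies (Averkov and Bianchi 2009). The heat content, another functional of the intersection volumes, determines a triangle among triangles (Meyerson and McDonald 2017).

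Our question is a continuous version of the scenery reconstruction problem (Benjamini and Kesten 1996). Matzinger and Lember (2006) reconstruct colourings of a cycle from temporal correlations, and Matzinger and Popov (2007) treat point sceneries on the line. The closest work is Gross (2020). He reconstructs open sets with null boundary on the torus when the Fourier coefficients of the transition density are distinct and non-zero. This covers Brownian motion whose drift has rationally independent coordinates. The criterion fails for every symmetric motion, and Gross treats symmetric motions only on the circle. We know of no published uniqueness theorem for arbitrary sets under isotropic motion in $\mathbb R^d$ or $S^d$ with $d\geq2$.

Several ideas in our proofs come from elsewhere.

- Building a metric space from the neighbourhoods of a set, inside an operator algebra, is the idea of Belishev's (2013) wave spectrum.
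- Lemma 6.2 uses a device from Helgason's (1999) support theorem, and Lemma 6.3 is an elementary case of Egorov's theorem.
- The partitions we obtain are equidistant decompositions; see Kapovitch and Lytchak (2022) and Lytchak and Wilking (2024).
- Our construction of a centre follows the soul construction of Cheeger and Gromoll (1972). Our treatment of one-dimensional classes parallels Gromoll and Grove (1985).

**Contribution of the paper.** We prove that all windows in $\mathbb R^d$ are determined if and only if $d\le3$ (Theorems 4.1 and 5.1). We list all exceptions for $d=4$ (Theorem 5.2), and settle the corresponding problem on spheres (Corollaries 4.2 and 5.1).

The main tool holds in every dimension. Two indistinguishable windows are unions of corresponding classes of an equidistant decomposition (Theorem 3.1). To prove this we regard the intersection volumes of all orders as moments of two non-commuting operators. We then extract distance functions and straight-line motion from the algebra that these operators generate.

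Our results concern identifiability. We give no estimation rates, and we do not list all exceptions for $d\ge5$.

**Organization of the paper.** Section 2 turns equality in law into an operator identity. Section 3 describes indistinguishable windows. Sections 4 and 5 contain the uniqueness and non-uniqueness results. The statements of Sections 3, 4 and 5 are proved in Sections 6, 7 and 8.

**Notation.** We write $P_t=e^{t\Delta/2}$ for the heat semigroup and $\rho_S(x)$ for the distance from $x$ to a set $S$. A bounded function is identified with the operator of multiplication by it. Let $\nu\in\mathbb R^m$ be a unit vector, and let $C\subset\mathbb R^m$ be symmetric in the hyperplane $\nu^\perp$. Spinning $C$ about this hyperplane gives
$$C^{(j)}_\nu:=\{(u,z)\in\mathbb R^j\times\nu^\perp:\ |u|\nu+z\in C\}\subset\mathbb R^{m+j-1}.$$

## 2 Properties of the Smoluchowski process

### 2.1 Generating functional

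For $t_1<\dots<t_n$ put
$$V_B(t_1,\dots,t_n):=\mathbb E\,{\rm vol}\bigcap_{j=1}^n(B-Y_{t_j})=\big\langle \mathbf 1_B,\;P_{t_2-t_1}\mathbf 1_B\cdots P_{t_n-t_{n-1}}\mathbf 1_B\big\rangle. \tag{2.1}$$
Theorem 2.1 of Goldenshluger and Jacobovic (2021) can be written as
$$\ln\mathbb E\prod_{j=1}^n z_j^{N_B(t_j)}=\lambda\sum_{\emptyset\ne I\subseteq\{1,\dots,n\}}V_B(t_j,\,j\in I)\prod_{j\in I}(z_j-1),\qquad z_j\in[0,1]. \tag{2.2}$$
Indeed, by Campbell's formula the left side equals $\lambda\int\mathbb E\big[\prod_j\big(1+(z_j-1)\mathbf 1_B(x+Y_{t_j})\big)-1\big]dx$, and it remains to expand the product.

### 2.2 An intertwining operator

**Proposition 2.1.** *Fix $\delta>0$. For windows $B,B'\subset\mathbb R^d$ the following are equivalent.*

(a) *$B$ and $B'$ are indistinguishable.*

(b) *The sequences $(\mathbf 1\{N_B(j\delta)>0\})_{j\ge0}$ and $(\mathbf 1\{N_{B'}(j\delta)>0\})_{j\geq0}$ have the same law.*

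(c) *There is a bounded operator $W$ on $L^2(\mathbb R^d)$ that commutes with every $P_t$ and satisfies*
$$W\mathbf 1_B=\mathbf 1_{B'},\qquad W^*\mathbf 1_{B'}=\mathbf 1_B,\qquad W(\mathbf 1_Bu)=\mathbf 1_{B'}Wu\quad(u\in L^2).$$

*Proof.* Clearly (a) implies (b). By (2.1) and (2.2), (c) implies (a).

Assume (b). Setting all $z_j=0$ in (2.2) and inducting on $n$, we get $V_B=V_{B'}$ at multiples of $\delta$. For a word $q$ in two letters, let $q(B)$ be the operator obtained by substituting $\mathbf 1_B$ and $P_\delta$. Both are self-adjoint, so $\langle q(B)\mathbf 1_B,\tilde q(B)\mathbf 1_B\rangle$ is a value of $V_B$ at multiples of $\delta$.

Hence $q(B)\mathbf 1_B\mapsto q(B')\mathbf 1_{B'}$ extends to a unitary map between the closed spans of these vectors. The spans reduce the substituted operators. Extend the map by zero to obtain $W$. It commutes with $P_\delta$, and so with its Borel functions, which include every $P_t$. ∎

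**Remark 2.1.** (i) A term of (2.2) that involves two times at distance $s$ is at most $\lambda\,{\rm vol}(B)^2(2\pi s)^{-d/2}$ in absolute value. So $N_B$ is mixing, and one infinite binary record determines its law almost surely.

(ii) The step from (b) to (c) uses only that $P_\delta$ is an injective real function of $\Delta$. Our uniqueness results in $\mathbb R^d$ therefore also hold for isotropic stable motions.

## 3 Indistinguishable windows

Let $M=M_1\sqcup M_2$ consist of two copies of $\mathbb R^d$, with $B\subset M_1$ and $B'\subset M_2$. Distances and convex hulls are taken within each copy. Given an equivalence relation on $M$, we call a function *basic* if it is constant on each class.

**Theorem 3.1.** *Let $B,B'\subset\mathbb R^d$ be indistinguishable. After translating each of them, there is an equivalence relation $\sim$ on $M$ with the following properties.*

(i) *Every class is compact and meets both copies. The functions $|x|$, $\rho_{B\sqcup B'}$ and $\rho_F$, for any class $F$, are basic.*

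(ii) *$\int_{M_1}\varphi=\int_{M_2}\varphi$ for every continuous basic $\varphi$ with compact support.*

(iii) *There are $m\in\{1,\dots,d\}$ and a dense open union of classes $\Omega$ such that each class $F\subset\Omega$ is a $C^{1,1}$ submanifold of dimension $k:=d-m$. It has a Lipschitz orthonormal normal frame $e_1,\dots,e_m$ for which the class of*
$$T(y,w):=\sum_{i=1}^m w_ie_i(y),\qquad y\in F,\ w\in\mathbb R^m,$$
*does not depend on $y$. There is $w_0\in\mathbb R^m$ with $T(y,w_0)=y$ for all $y\in F$.*

**Theorem 3.2.** *If $k\le1$ or $m=1$ in Theorem 3.1, then $B$ and $B'$ are congruent.*

**Remark 3.1.** A window that is not determined is thus very special. A dense open subset of $\mathbb R^d$ must be partitioned into compact submanifolds of one dimension $k$, with $2\le k\le d-2$. On each of them, the distance to the window and the distance to one fixed point are both constant.

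## 4 Uniqueness

**Theorem 4.1.** *If $d\le3$, then every window in $\mathbb R^d$ is determined.*

**Corollary 4.1.** *In every dimension, a window whose convex hull is a polytope is determined.*

Let $\Theta$ be stationary Brownian motion on the sphere $S^n$. The *trace* of a set $D\subset S^n$ is the process $\mathbf 1_D(\Theta_t)$, $t\ge0$. By ergodicity, one path of the trace determines its law almost surely.

**Corollary 4.2.** *Let $n\le2$. If two closed sets in $S^n$ have traces with the same law, then they are congruent up to a null set. The same holds for two open sets.*

The case $n=1$ is essentially due to Gross (2020).

## 5 Non-uniqueness in dimension four and higher

**Theorem 5.1.** *Let $d\ge4$, and let $C\subset\mathbb R^{d-2}$ be a window symmetric in both $\nu^\perp$ and $\nu'^\perp$. Suppose that $C$ is invariant under the rotation through $2\pi/j$, for some $j\ge3$, in a plane containing $\nu$ and $\nu'$. Then $C^{(3)}_\nu$ and $C^{(3)}_{\nu'}$ are indistinguishable.*

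*In particular, in $\mathbb R^3\times\mathbb R^{d-3}$ the convex bodies*
$$\{|u|\le1,\ |z_1|\le1,\ |z_i|\le 1\text{ for }i\ge2\}\quad\text{and}\quad\{|u|+|z_1|\le\sqrt2,\ |z_i|\le1\text{ for }i\ge2\}$$
*are indistinguishable and not congruent.*

For $d=4$ these are a cylinder and a double cone, each of volume $8\pi/3$. In that dimension the construction accounts for every exception.

**Theorem 5.2.** *Two non-congruent windows in $\mathbb R^4$ are indistinguishable if and only if they are congruent to $C^{(3)}_\nu$ and $C^{(3)}_{\nu'}$ for some planar window $C$ and vectors $\nu,\nu'$ as in Theorem 5.1.*

**Corollary 5.1.** *For every $n\ge3$ there are two closed sets in $S^n$, each the closure of its interior, whose traces have the same law. One has three connected components and the other has two.*

## 6 Proofs for Section 3

### 6.1 Auxiliary results

Put $\hat B=B\sqcup B'$. Let $\mathcal M$ be the von Neumann algebra on $L^2(M)$ generated by $\mathbf 1_{\hat B}$ and the heat semigroup. It contains every bounded Borel function of $\Delta$.

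Let $W$ be as in Proposition 2.1. The block diagonal operators $(A_1,A_2)$ with $WA_1=A_2W$ and $W^*A_2=A_1W^*$ form a von Neumann algebra that contains the generators. It therefore contains $\mathcal M$.

Set $\mathcal A=\mathcal M\cap L^\infty(M)$. This algebra is closed under bounded Borel functions and bounded pointwise limits.

**Lemma 6.1.** *If $\varphi=(\varphi_1,\varphi_2)\in\mathcal A\cap L^2(M)$, then $\|\varphi_1\|_2=\|\varphi_2\|_2$.*

*Proof.* By (2.1), ${\rm vol}(B)={\rm vol}(B')$. The functions $u_t=(2\pi t)^{d/2}P_t\mathbf 1_{\hat B}/{\rm vol}(B)$ take values in $[0,1]$ and tend to $1$ pointwise as $t\to\infty$. The operator $W$ maps $\varphi u_t|_{M_1}$ to $\varphi u_t|_{M_2}$, and $W^*$ maps it back. In the limit $W\varphi_1=\varphi_2$ and $W^*\varphi_2=\varphi_1$, which gives the claim. ∎

**Lemma 6.2.** *Let $\mathbf 1_A\in\mathcal A$, and let $S$ be the support of Lebesgue measure restricted to $A$. Then $e^{-\rho_S}\in\mathcal A$.*

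*Proof.* Since $e^{-\rho_S}=\int_0^\infty \mathbf 1\{\rho_S<r\}e^{-r}dr$, it suffices to show that $\mathbf 1\{\rho_S<r\}\in\mathcal A$.

Call $\kappa\in C^\infty[0,\infty)$ admissible if its support lies in $[0,r^2)$. Convolution with $\kappa(|x|^2)$ is a bounded function $K_\kappa$ of $\Delta$. Hence $\mathcal M$ contains the projection onto the closed span $\mathcal L$ of the ranges of all $K_\kappa\mathbf 1_A$. Clearly $\mathcal L\subseteq L^2(\{\rho_S<r\})$. We show equality.

Let $g\perp\mathcal L$. The smooth function $K_\kappa g$ vanishes almost everywhere on $A$. So it vanishes to infinite order at each density point $x_0$ of $A$. Thus, for all multi-indices $\alpha$,
$$\int g(x_0+x)\,\partial^\alpha[\kappa(|x|^2)]\,dx=0 .$$
The derivative equals $(2x)^\alpha\kappa^{(|\alpha|)}(|x|^2)$ plus terms $x^\beta\tilde\kappa(|x|^2)$ with $|\beta|<|\alpha|$ and $\tilde\kappa$ admissible. Every admissible function is the derivative of an admissible function. By induction on $|\alpha|$, all moments of the compactly supported function $g(x_0+x)\kappa(|x|^2)$ vanish.

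So $g=0$ on the ball of radius $r$ about $x_0$. These balls cover $\{\rho_S<r\}$, because density points of $A$ are dense in $S$. ∎

**Lemma 6.3.** *Let $\varphi\in\mathcal A\cap C_0(M)$, and let $\psi\in\mathcal A$ be real and continuously differentiable. Then $x\mapsto\varphi(x+\nabla\psi(x))$ belongs to $\mathcal A$.*

*Proof.* The unitary operator $U_h=e^{ih\Delta/2}e^{i\psi/h}$ lies in $\mathcal M$, and hence so does $U_h^*\varphi U_h$. On each copy, a Fourier computation gives
$$\big(U_h^*e^{i\xi\cdot x}U_hu\big)(x)=\exp\Big\{i\xi\cdot x+\frac{ih|\xi|^2}{2}+i\,\frac{\psi(x+h\xi)-\psi(x)}{h}\Big\}\,u(x+h\xi).$$
As $h\to0$ this tends in $L^2$ to $e^{i\xi\cdot(x+\nabla\psi(x))}u(x)$.

By Fourier inversion and dominated convergence, $U_h^*\varphi U_h$ tends strongly to multiplication by $\varphi(x+\nabla\psi(x))$ when $\varphi$ is a Schwartz function. Uniform approximation extends this to all of $C_0$. Finally, $\mathcal M$ is strongly closed. ∎

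### 6.2 Proof of Theorem 3.1

**1⁰. The classes.** Let $\mathcal C=\mathcal A\cap C_0(M)$. Write $x\sim y$ if $\varphi(x)=\varphi(y)$ for all $\varphi\in\mathcal C$. By Lemma 6.2, $e^{-\rho_{\hat B}}\in\mathcal C$. So the classes are compact and $\rho_{\hat B}$ is basic.

By the Stone–Weierstrass theorem, $\mathcal C$ consists of all basic functions in $C_0(M)$. Multiplying by $e^{-\rho_{\hat B}/j}$ and letting $j\to\infty$, we see that *a bounded continuous function lies in $\mathcal A$ if and only if it is basic.* Lemma 6.1, applied to $\sqrt\varphi$ for $\varphi\ge0$, gives (ii).

Fix a class $F$. Choose a dense sequence $(\varphi_j)$ in $\mathcal C$ with $\varphi_1=e^{-\rho_{\hat B}}$, and put
$$A_\varepsilon=\Big\{\sum_j2^{-j}\min\big(1,|\varphi_j-\varphi_j(F)|\big)<\varepsilon\Big\}.$$
For small $\varepsilon$ these open sets are bounded, and their closures decrease to $F$. Their indicators lie in $\mathcal A$, so by Lemma 6.1 they meet both copies. Hence $F$ meets both copies and $\rho_{A_\varepsilon}\to\rho_F$. By Lemma 6.2, $\rho_F$ is basic. It follows that the distance to any union of classes is basic.

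**2⁰. Motion along gradients.** Let $\mathcal D$ be the space of bounded real basic functions with Lipschitz gradient. If $\varphi$ is bounded and basic, then so is
$$\inf_y\Big\{\varphi(y)+\frac{|x-y|^2}{2t}\Big\}=\inf_F\Big\{\varphi(F)+\frac{\rho_F(x)^2}{2t}\Big\},$$
and so is the analogous supremum. Lasry and Lions (1986) prove that, for bounded uniformly continuous $\varphi$ and $0<s<t$, the function
$$x\mapsto\sup_z\inf_y\Big\{\varphi(y)+\frac{|z-y|^2}{2t}-\frac{|x-z|^2}{2s}\Big\}$$
has a Lipschitz gradient and tends uniformly to $\varphi$ as $t\to0$. Hence $\mathcal D$ separates the classes.

By Lemma 6.3,
$$x\sim y\quad\Longrightarrow\quad x+\nabla\psi(x)\sim y+\nabla\psi(y),\qquad\psi\in\mathcal D. \tag{6.1}$$
Differentiating $\varphi(x+t\nabla\psi(x))$ at $t=0$ shows that $\nabla\varphi\cdot\nabla\psi$ is basic for $\varphi,\psi\in\mathcal D$.

Put $E_x=\{\nabla\psi(x):\psi\in\mathcal D\}$. For $x\sim y$, the rule $\nabla\psi(x)\mapsto\nabla\psi(y)$ therefore defines a linear isometry $\iota_{xy}:E_x\to E_y$.

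**3⁰. The centre.** Let $S$ be a compact union of classes. The function
$$\lim_{R\to\infty}\ \sup\big\{\rho_S(F)-\rho_F(x):\ F\text{ a class with }\rho_S(F)\ge R\big\}$$
is basic. It equals $\limsup_{|z|\to\infty}(\rho_S(z)-|z-x|)=\max_{|\theta|=1}\min_{p\in S}\theta\cdot(x-p)$, with $z$ and $p$ in the copy of $x$. It is non-positive exactly on ${\rm conv}\,S$. So ${\rm conv}\,S$ is a union of classes.

By Zorn's lemma there is a minimal non-empty compact union of classes $K$ that is convex in each copy. Every class in $K$ has convex hull $K$, and so contains the extreme points of $K$. Hence $K$ is a single class.

Let $\pi$ be the nearest point projection onto $K$. A cut-off of $-\rho_K^2$ lies in $\mathcal D$. By (6.1), the map $x\mapsto2\pi(x)-x$ preserves $\sim$.

Suppose that $K_i=K\cap M_i$ is not a point. Take $p$ in its relative interior and $q$ in its relative boundary. Take an outer unit normal $\nu$ at $q$ that is parallel to the affine hull of $K_i$. The class of $q+\nu$ is at distance $1$ from every point of $K$. So it contains a point $y\in M_i$ with $|y-p|=1=\rho_K(y)$.

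Then $\pi(y)=p$, and $y-p$ is orthogonal to the affine hull of $K_i$. Hence $\rho_K(2p-y)=1$. But $2p-y\sim q-\nu$ and $\rho_K(q-\nu)<1$, a contradiction.

So $K$ has one point in each copy, and we take these points as origins. Then $|x|$ is basic, which completes (i). Cut-offs of $|x|^2/2$ lie in $\mathcal D$, so $x\in E_x$ and $\iota_{xy}x=y$. Now (6.1) reads
$$v\sim\iota_{xy}v\qquad\text{for all }x\sim y\text{ and }v\in E_x. \tag{6.2}$$
In particular, $x\sim y$ implies $tx\sim ty$ for all real $t$.

**4⁰. Regular classes.** Let $m=\max_x\dim E_x$ and $\Omega=\{x:\dim E_x=m\}$. Since $\dim E_x$ is basic and lower semicontinuous, $\Omega$ is an open union of classes.

Suppose that $\dim E_x$ has a constant value $m'$ near a point $z$. Choose $m'$ functions in $\mathcal D$ with independent gradients at $z$. Every function in $\mathcal D$ is constant on their connected local level sets, and $\mathcal D$ separates the classes. So near $z$ the class of $z$ is a $C^{1,1}$ submanifold with normal space $E_z$.

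If $p$ is a nearest point to $z$ in another class, then by (i) $z$ is a nearest point to $p$ in its own class. Hence $p-z\in E_z$, and $p\in E_z$. Thus $E_z$ meets every class.

Now take $\Psi=(\psi_1,\dots,\psi_m)\in\mathcal D^m$ with orthonormal gradients at a point of $\Omega$. The set $\Psi(E_z)=\Psi(M)$ has interior points in $\mathbb R^m$ and is a $C^1$ image of $\mathbb R^{m'}$. Hence $m'=m$. Since $\dim E_x$ is locally constant on a dense open set, $\Omega$ is dense.

For a class $F\subset\Omega$, choose $\Psi$ as above at one point of $F$ and put $e_i=\nabla\psi_i$. The frame is orthonormal along $F$, and $\iota_{xy}T(x,w)=T(y,w)$. Now (iii) follows from (6.2) and $\iota_{xy}x=y$. ∎

### 6.3 Proof of Theorem 3.2

Fix a class $F\subset\Omega$. For a basic function $\varphi$ put $f_\varphi(w)=\varphi(T(y,w))$, and put $C=\{w:T(y,w)\in\hat B\}$. Neither depends on $y\in F$.

Let $L$ be a connected component of $F$ and let $x$ lie in the same copy. If $y\in L$ is nearest to $x$, then $x-y\in E_y$. Hence
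$$\text{every point of the copy containing }L\text{ has the form }T(y,w)\text{ with }y\in L. \tag{6.3}$$

Call $w$ *regular* if $T(y,w)\in\Omega$. Let $G$ be the group of all $h\in O(m)$ such that $T(y,hw)\sim T(y,w)$ for every $w$. The set $C$ is $G$-invariant.

**Lemma 6.4.** *Suppose that $k\geq1$ and that the derivative of each $e_i$ along $F$ is almost everywhere tangent to $F$. Let $S_w(y)$ be the derivative of $T(\cdot,w)$ at $y$, viewed as an endomorphism of the tangent space of $F$.*

(a) *Regular vectors are dense, and $G$ is finite. If $w$ is regular and $T(y,\tilde w)\sim T(y,w)$, then $\tilde w\in Gw$.*

(b) *Each component $L$ of $F$ has a subset of full measure on which $\det S_w(y)\det S_w(\tilde y)\ge0$ for all $y,\tilde y$ and all $w$.*

(c) *Let $\omega_1,\omega_2$ be continuous functions such that $\int_{M_i}\varphi=\int_{\mathbb R^m}f_\varphi\,\omega_i$ for all continuous basic $\varphi$ with compact support. Then*
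$$\sum_{h\in G}\omega_1(hw)=\sum_{h\in G}\omega_2(hw),\qquad w\in\mathbb R^m. \tag{6.4}$$

*Proof.* Let $y$ be a point at which the frame is differentiable. The polynomial $w\mapsto\det S_w(y)$ equals $1$ at $w_0$, so it is non-zero on a dense set. For $w$ in this set and $\varphi\in\mathcal D$, the gradient $\nabla\varphi(T(y,w))$ is orthogonal to the range of $S_w(y)$, which is $E_y^\perp$. By continuity,
$$\nabla\varphi(T(y,w))=T(y,\nabla f_\varphi(w))\qquad\text{for all }y\in F,\ w\in\mathbb R^m. \tag{6.5}$$
So $E_{T(y,w)}=E_y$ when $w$ is regular.

(a) Where $\det S_w(y)\neq0$, the continuous map $T$ has an invertible derivative. By a degree argument, it sends neighbourhoods of $(y,w)$ onto neighbourhoods of $T(y,w)$. These meet $\Omega$, so regular vectors are dense.

If $w$ is regular and $T(y,\tilde w)\sim T(y,w)$, then the corresponding map $\iota$ is an isometry of $E_y$. By (6.2) it defines an element of $G$ that sends $w$ to $\tilde w$.

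The set $F\cap E_y$ is finite, because $E_y$ is the normal space of $F$ at each of its points. So $Gw_0$ is finite. An element $h\in G$ is determined by $hw_0$, since $\nabla f_\varphi(hw_0)=h\nabla f_\varphi(w_0)$ and the vectors $\nabla f_\varphi(w_0)$ fill $\mathbb R^m$. Hence $G$ is finite.

(b) Let $w$ be regular. By (6.5) there are $\varphi_i\in\mathcal D$ with $e_i(y)=\nabla\varphi_i(T(y,w))$ for all $y$. Since $y=T(y,w_0)$, the map $T(\cdot,w)$ has a Lipschitz inverse. It is thus a bi-Lipschitz map of $L$ into a $k$-dimensional class, with the same tangent spaces at corresponding points. Orient both manifolds by the frame. The Jacobian $\det S_w$ of such a map has constant sign almost everywhere. Apply this to a countable dense set of regular $w$, and use continuity in $w$.

(c) Let $f$ be continuous and $G$-invariant, with compact support in the open set of regular vectors. By (a) and (6.3), the rule $\varphi(T(y,w))=f(w)$ defines a basic function on $M$. It is continuous because $F$ is compact and $|T(y,w)|=|w|$. Theorem 3.1(ii) gives $\int f\omega_1=\int f\omega_2$. So (6.4) holds for regular $w$, and by density for all $w$. ∎

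We now prove the theorem.

**1⁰. The cases $k=0$ and $m=1$.** If $k=0$, then $T(y,\cdot)$ is an isometry of $\mathbb R^d$. It maps $C$ onto $B$ for $y\in M_1$, and onto $B'$ for $y\in M_2$.

If $m=1$ and $d\ge2$, then $F$ is a closed hypersurface on which $|x|$ is constant. So it is a full sphere in each copy. By dilation, any two points of equal norm are equivalent. Hence $B=B'$.

**2⁰. The frame equations for $k=1$.** Let $\gamma:\mathbb R\to L$ be a periodic unit speed parametrization of a component of $F$, and let $\tau=\gamma'$. For almost every $s$ and all $w$,
$$\partial_sT(\gamma(s),w)=(n(s)\cdot w)\,\tau(s)+T(\gamma(s),a(s)w),\qquad\tau'(s)=-T(\gamma(s),n(s)). \tag{6.6}$$
Here $n(s)\in\mathbb R^m$ and the skew-symmetric matrix $a(s)$ are bounded. Taking $w=w_0$ gives $n(s)\cdot w_0=1$ and $a(s)w_0=0$.

For $\varphi\in\mathcal D$ write
$$\nabla\varphi(T(\gamma(s),w))=T(\gamma(s),\nabla f_\varphi(w))+\beta_\varphi(s,w)\tau(s).$$
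This vector is orthogonal to $\partial_sT$. So for $w$ near $w_0$,
$$\beta_\varphi(s,w)=-\nabla f_\varphi(w)\cdot b(s,w),\qquad b(s,w):=\frac{a(s)w}{n(s)\cdot w}.$$

The function $\beta_\varphi$ is continuous in $s$. Since $|\nabla\varphi|^2$ is basic, $\beta_\varphi^2$ depends neither on $s$ nor on $L$. For $w$ near $w_0$ the vectors $\nabla f_\varphi(w)$ fill $\mathbb R^m$. It follows that $b(s,w)$ does not depend on $s$, and depends on $L$ only through a sign.

As $b$ is rational in $w$, this sign can be chosen independently of $w$. Reversing $\gamma$ changes it. So we may orient the components in both copies so that they all have the same function $b$. Its derivative at $w_0$ is $a$. Hence $a$ is one constant matrix for all components.

**3⁰. The case $k=1$, $a\ne0$.** Now $b$ also determines $n$. Take components $L\subset M_1$ and $L'\subset M_2$, with parametrizations $\gamma$ and $\tilde\gamma$. Their orthonormal frames $(\tau,e_1,\dots,e_m)$ solve the same linear system (6.6).

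The orthogonal map $g$ that matches the frames at $s=0$ therefore satisfies $gT(\gamma(s),w)=T(\tilde\gamma(s),w)$ for all $s$ and $w$. By (6.3), $gx\sim x$ for all $x\in M_1$. Hence $gB=B'$.

**4⁰. The case $k=1$, $a=0$.** Lemma 6.4 applies with $\det S_w=n(s)\cdot w$. By part (b) and $n(s)\cdot w_0=1$, the vector $n$ is constant on each component. Take $L\subset M_1$ and put $\nu=n/|n|$.

By (6.6), $T(\gamma(s),w)$ is constant for $w\perp\nu$, while $T(\gamma(s),\nu)$ rotates uniformly in the plane orthogonal to these fixed vectors. So $B$ is congruent to $C^{(2)}_\nu$, and we may take $\omega_1(w)=\pi|\nu\cdot w|$. Likewise $B'$ is congruent to $C^{(2)}_{\nu'}$, and $\omega_2(w)=\pi|\nu'\cdot w|$.

The left side of (6.4) is a sum of convex functions. It fails to be differentiable exactly on the hyperplanes $h\nu^\perp$, $h\in G$. The same holds for the right side with $\nu'$. Hence $\nu'=\pm h\nu$ for some $h\in G$. Since $hC=C$, the windows are congruent. ∎

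## 7 Proofs for Section 4

### 7.1 Proof of Theorem 4.1

Since $k+m=d\le3$ and $m\geq1$, either $k\le1$ or $m=1$. Apply Theorem 3.2. ∎

### 7.2 Proof of Corollary 4.1

Let $B'$ be indistinguishable from $B$, and apply Theorem 3.1. Call $p\in M_1$ *finite* if its class has finitely many points in $M_1$. Let $Z$ be the linear span of the finite points.

Choose a finite union $S$ of classes of finite points such that $S\cap M_1$ spans $Z$. By step 3⁰ of Section 6.2, $t\,{\rm conv}(S\cup-S)$ is a union of classes. Letting $t\to\infty$, we see that $\rho_Z$ is constant on the part of each class in $M_1$.

Suppose that $Z\ne\mathbb R^d$. For small $\varepsilon>0$, the maximizers of $\rho_Z(x)+\varepsilon|x|^2$ on the polytope ${\rm conv}\,B$ lie outside $Z$. They are vertices, because the function is strictly convex. Any point of $M_1$ equivalent to a maximizer is a maximizer. So they are finite points outside $Z$, a contradiction. Hence $Z=\mathbb R^d$.

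Let $L\subset M_1$ be a component of a class in $\Omega$. By (6.3), a finite point $p$ equals $T(y,w)$ for some $y\in L$. The continuous map $T(\cdot,w)$ takes finitely many values on $L$, so it is constant. Thus $p\in E_y$ for every $y\in L$. Therefore $m=d$, and Theorem 3.2 applies. ∎

### 7.3 Proof of Corollary 4.2

By taking complements we may assume that the sets $D,D'$ are closed. In $\mathbb R^{n+1}$ put
$$B=\{r\theta:\ 0\le r\le1,\ \theta\in D\}\cup\{2\le|x|\le3\},$$
define $B'$ in the same way, and pass to the corresponding windows.

Start Brownian motion uniformly on a sphere about the origin. It then has the skew product form $R_t\Theta_{A_t}$, where $\Theta$ is stationary and independent of $(R,A)$. So $V_B$ depends only on the law of the trace of $D$, and $V_B=V_{B'}$.

By (2.2) and Theorem 4.1, the two windows are congruent. The congruence preserves their common convex hull, so it fixes the origin. It then maps $D$ onto $D'$ up to a null set. ∎

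## 8 Proofs for Section 5

### 8.1 Proof of Theorem 5.1

Put $\ell_\nu(w)=\nu\cdot w$. For a function $f$ on $\mathbb R^{d-2}$ that is symmetric in $\nu^\perp$, let $\tilde f(u,z)=f(|u|\nu+z)$, with $u\in\mathbb R^3$. Polar coordinates give $\|\tilde f\|_2^2=2\pi\|\ell_\nu f\|_2^2$.

We use the classical reduction of the radial heat equation in $\mathbb R^3$ to the line, $r(\partial_r^2+\frac2r\partial_r)g=\partial_r^2(rg)$. It shows that the map $\tilde f\mapsto\ell_\nu f$ intertwines the heat semigroups of $\mathbb R^d$ and $\mathbb R^{d-2}$. This map also intertwines multiplication by the indicators of $C^{(3)}_\nu$ and $C$. By (2.1),
$$V_{C^{(3)}_\nu}(t_1,\dots,t_n)=2\pi\big\langle\ell_\nu\mathbf 1_C,\ P_{t_2-t_1}\mathbf 1_C\cdots P_{t_n-t_{n-1}}(\ell_\nu\mathbf 1_C)\big\rangle. \tag{8.1}$$

The right side is a quadratic form in $\nu$, invariant under the orthogonal symmetries of $C$. A quadratic form on a plane that is invariant under rotation through $2\pi/j$, $j\ge3$, is constant on the unit circle. So (8.1) has the same value at $\nu$ and $\nu'$. By (2.2), the two windows are indistinguishable.

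The stated bodies arise from $C=[-1,1]^{d-2}$, $\nu=(1,0,\dots,0)$ and $\nu'=(1,1,0,\dots,0)/\sqrt2$. The second body has isolated extreme points and the first has none. So they are not congruent. ∎

### 8.2 Proof of Theorem 5.2

Sufficiency is Theorem 5.1. Conversely, let $B,B'\subset\mathbb R^4$ be indistinguishable and not congruent. By Theorem 3.2, $k=m=2$. We use the notation of Section 6.3.

**1⁰. The shape of the classes.** Each component $L$ of $F$ is a surface in a sphere of radius $r=|w_0|$. After a constant rotation of the frame, $e_1(y)=y/r$, and $e_2$ is a unit normal of $L$ in that sphere. The derivatives of both are tangent to $L$, so Lemma 6.4 applies. In terms of the principal curvatures of $L$ in the sphere,
$$\det S_w(y)=\big(w_1/r-\kappa_1(y)w_2\big)\big(w_1/r-\kappa_2(y)w_2\big).$$

If $\kappa_1\ne\kappa_2$ at a point of the set in Lemma 6.4(b), this polynomial changes sign across two lines. It must then vanish on the same two lines at all points of that set. So the pair $\{\kappa_1,\kappa_2\}$ is almost everywhere constant.

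Otherwise $de_2=-\kappa\,dy$ almost everywhere, for a bounded function $\kappa$. Exterior differentiation gives $d\kappa\wedge dy=0$ in the sense of distributions. The product is defined because $dy$ has Lipschitz coefficients. So $\kappa$ is constant.

In both cases $L$ has constant mean curvature, and is smooth by elliptic regularity. A closed connected surface in a 3-sphere with constant principal curvatures is a round sphere or a product of two circles (Cecil and Ryan 2015, Chapter 3). By (6.3), each copy is therefore of one of two types.

- *Spherical type.* The window is congruent to $C^{(3)}_\nu$, and $\omega(w)=2\pi(\nu\cdot w)^2$.
- *Toric type.* For an orthonormal basis $\nu_1,\nu_2$ of $\mathbb R^2$, the window is congruent to $\{(u_1,u_2)\in\mathbb R^2\times\mathbb R^2:|u_1|\nu_1+|u_2|\nu_2\in C\}$, and $\omega(w)=\pi^2|\nu_1\cdot w||\nu_2\cdot w|$.

The reflections in $\nu^\perp$, or in $\nu_1^\perp$ and $\nu_2^\perp$, preserve the sets $T(L,w)$. So they belong to $G$.

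**2⁰. Comparison of the two copies.** For the spherical type, the sum in (6.4) is smooth. For the toric type, its restriction to the unit circle has corners exactly on the lines $h\nu_i^\perp$, $h\in G$. These cannot cancel, since all jumps of the derivative are positive. So both copies have the same type.

If both are toric, some $h\in G$ maps one of $\nu_1^\perp,\nu_2^\perp$ to $\nu_1'^\perp$. It then maps the other to $\nu_2'^\perp$, and the windows are congruent. This is excluded.

So $B$ and $B'$ are congruent to $C^{(3)}_\nu$ and $C^{(3)}_{\nu'}$, with $\nu'\ne\pm\nu$. The set $C$ is a window because $B$ is. The finite group $G$ contains two different reflections, so it is dihedral of order $2j$ with $j\ge2$.

If $j=2$, then $\nu'\perp\nu$, and (6.4) gives $(\nu\cdot w)^2=(\nu'\cdot w)^2$ for all $w$, which is false. Hence $j\ge3$, and $C$ is invariant under rotation through $2\pi/j$. ∎

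### 8.3 Proof of Corollary 5.1

Put $m=n-1\ge2$ and $C=\{w\in S^{m-1}:{\rm Re}(w_1+iw_2)^4\ge1/2\}$. Take $\nu,\nu'$ as at the end of Section 8.1. The sets $C^{(3)}_\nu$ and $C^{(3)}_{\nu'}$ lie in $S^n$. In coordinates they are $\{H\ge1/2\}$ and $\{H\le-1/2\}$, where
$$H(u,z)=|u|^4-6|u|^2z_1^2+z_1^4.$$

Write $(z_1,|u|)=r(\cos\theta,\sin\theta)$ with $\theta\in[0,\pi]$. Then $H=r^4\cos4\theta$. So the first set has three components, around $\theta=0,\pi/2,\pi$, and the second has two, around $\theta=\pi/4,3\pi/4$. Each is the closure of its interior.

The map $\tilde f\mapsto\ell_\nu f$ is a constant multiple of an isometry from the $O(3)$-invariant functions in $L^2(S^n)$ into $L^2(S^{m-1})$. It sends spherical harmonics of degree $l$ to spherical harmonics of degree $l+1$. The corresponding eigenvalues of $-\Delta$ are $l(l+m)$ and $l(l+m)+m-1$.

So (8.1) holds for the joint moments of the trace, with the heat semigroup of $S^{m-1}$, a different constant and the extra factor $e^{(m-1)(t_{\max}-t_{\min})/2}$. Neither the constant nor the factor depends on $\nu$. The set $C$ is invariant under rotation through $\pi/2$ in the first two coordinates. As in Section 8.1, all joint moments of the two traces agree, and hence so do their laws. ∎
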